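\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\HH}{\mathbb H}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\red}{\mathrm{red}}
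\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] #1 \end{enumerate}}

\begin{document}

\title[Extensions between irreducible representations]{On extensions between
irreducible representations of $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a geometric formula for the dimensions of all Ext-groups between irreducible
modules of a graded Hecke algebra of geometric type. It applies in particular to all
irreducible representations of classical $p$-adic groups and to all unipotent
representations. The input consists of the weights on the relative cohomology of explicit
affine varieties, built from Milnor fibres in transversal slices to the orbits of
Langlands parameters.

The same method computes the intertwining operators and the extensions between modules
induced from essentially tempered modules, with inducing data in arbitrary position.
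As an application we show that the space of homomorphisms between two standard
representations of $SO_{2n+1}(F)$ can have arbitrarily large dimension.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

For many reductive groups $\mc G(F)$ over a non-archimedean local field, the irreducible
smooth complex representations have been classified, and the composition factors of the
standard representations are given by intersection cohomology. Much less is known about
the ways in which irreducible representations can be glued together. The problem is to
find
\[
\Ext^i_{\mc G(F)}(\pi,\pi') \qquad \text{for all irreducible } \pi,\pi' \text{ and all } i .
\]
It is put forward in \cite{AdPr}, and the possibility of a geometric answer is raised in
the introduction of \cite{Sol2}. Answers are available for special pairs:
\begin{itemize}
\item generalized Steinberg representations \cite{Dat,Orl},
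\item tempered representations \cite{OpSo},
\item certain modules of Arthur type for $GL_n$ \cite{ChZh}, and modules with one
$K$-type \cite{Che}.
\end{itemize}
In addition there are a duality theorem \cite{Cha1} and methods for $\Ext^1$ \cite{Cha2}.
In this paper we treat all pairs of irreducible representations, in all degrees, in the
Bernstein blocks that are governed by graded Hecke algebras of geometric type.\\

\textbf{Irreducible modules}\\
Let $G$ be a complex reductive group, possibly disconnected, and let $\HH$ be the direct
sum of the graded Hecke algebras attached to the cuspidal supports for $G$. A central
character is given by a semisimple $\sigma \in \mf g$. Put
\[
K = Z_G(\sigma), \qquad V = \{ x \in \mf g : [\sigma,x] = -x \} .
\]
The irreducible $\HH$-modules $L_\alpha$ with this central character are labelled by pairs
$\alpha = (y,\rho)$, where $y$ represents a $K$-orbit in $V$ and
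$\rho \in \Irr (\pi_0 (K_y))$.

Locally $\HH$ is itself the Ext-algebra of the simple equivariant perverse sheaves on $V$,
and the $L_\alpha$ are multiplicity spaces. So extensions between the $L_\alpha$ are not
extensions between those perverse sheaves. The formality theorems of \cite{Ant,Sol1} match
complexes of sheaves with differential graded modules, but they do not exhibit the complex
that belongs to an irreducible module. Our substitute for it is as follows.

For each $y$ we take the usual transversal slice $S_y$, a finite group
$\Delta_y \subset K_y$ that meets every component, and a generic weighted homogeneous
$\Delta_y$-invariant polynomial $f_y$ on $S_y$ (Section \ref{sec:milnor}). For two orbits
we form the affine varieties
\begin{align*}
Z_{y,z} & = \{ (k,u) \in K \times S_y : k u \in S_z \} ,\\
\partial Z_{y,z} & = \{ (k,u) \in Z_{y,z} : f_y (u) = 1 \text{ or } f_z (k u) = 1 \} .
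\end{align*}
For $\alpha = (y,\rho)$ and $\beta = (z,\rho')$ we put
\[
B_i (\alpha,\beta) = \sum\nolimits_n \dim \Hom_{\Delta_y \times \Delta_z} \big(
\rho \boxtimes \rho'^\vee , \gr^W_{n+i} H^n (Z_{y,z},\partial Z_{y,z}) \big) ,
\]
where $W$ is Deligne's weight filtration. We order the labels by increasing dimension of
the orbits.

\begin{thmintro}\label{thm:A} \textup{(see Theorem \ref{thm:main})}\\
There is a unique upper unitriangular matrix $M$ with $B_0 = M M^T$. For all $i \geq 0$
\[
\big( \dim \Ext^i_\HH (L_\alpha,L_\beta) \big)_{\alpha,\beta} = M^{-1} B_i \, (M^{-1})^T .
\]
\end{thmintro}

By the equivalences of categories collected in \cite{Sol2}, this solves the above problem
for classical groups, for inner forms of $GL_n$ and $SL_n$, for principal series of
quasi-split groups and for unipotent representations (Theorem \ref{thm:padic}). The answer
is geometric, like the description of the extensions between Verma modules by the
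cohomology of Richardson varieties, see \cite{Vir}. We do not obtain a combinatorial rule,
nor the Yoneda products.\\

\textbf{Induced modules}\\
For parabolically induced modules no matrix has to be inverted. Let $G$ be connected. An
induction datum $\xi = (P,L,y)$ consists of a parabolic subgroup $P = LN$ with
$\sigma \in \mf l$ and a point $y$ in the open $K \cap L$-orbit of $V \cap \mf l$. Together
with a representation $\rho$ of a component group $A_\xi$, it defines an induced module
$I(\xi,\rho)$. Every module induced from an irreducible essentially tempered module is of
this form. Write $Y_\xi^+ = y + V \cap \mf n$ and $Y_\xi^- = y + V \cap \bar{\mf n}$.

\begin{thmintro}\label{thm:B} \textup{(see Theorem \ref{thm:ind} and Corollary \ref{cor:crit})}\\
Put $X_{\xi,\eta} = \{ (k,u) \in K \times Y_\eta^+ : k u \in Y_\xi^- \}$. Then
\[
\Ext^i_\HH \big( I(\eta,\rho'), I(\xi,\rho) \big) \cong \Hom_{A_\xi \times A_\eta} \Big(
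\rho \boxtimes \rho'^\vee , \bigoplus\nolimits_n \gr^W_{n-i} H^n_c (X_{\xi,\eta}) \Big) .
\]
For trivial $\rho$ and $\rho'$, there is a nonzero homomorphism if and only if some
Ext-group is nonzero, if and only if $X_{\xi,\eta}$ is nonempty.
\end{thmintro}

For unramified principal series this accounts for all intertwining operators, including
the nonstandard ones studied in \cite{Ree}. For standard modules, homomorphisms were
constructed from closure relations between orbits in \cite[\S 2]{Sol3}. Theorem
\ref{thm:B} finds all of them.

Between two standard representations of $GL_n (F)$ there is at most one homomorphism up to
scalars, because they embed in the space of Whittaker functions \cite{JaSh}. This analogue
of Verma's theorem fails badly for other groups.

\begin{thmintro}\label{thm:C} \textup{(see Theorem \ref{thm:verma})}\\
For every $k \geq 1$, the split group $SO_{12k^2+1}(F)$ has Iwahori-spherical standard
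representations $\pi,\pi'$, induced from generic data, with $\dim \Hom (\pi',\pi) \geq 2^k$.
\end{thmintro}

\textbf{The method}\\
Suppose that a module is obtained from a functor on sheaves which preserves purity and is
represented by a mixed complex. Then the weight filtration of that complex resolves the
module by projectives (Section \ref{sec:weights}). This is the weight complex of
\cite{GiSo}; weights were used to resolve standard modules of Ext-algebras by Kato
\cite{Kat}. To reach irreducible modules we need such functors that are also exact for the
perverse t-structure, since these produce semisimple modules. Microlocal stalks are exact,
but the purity argument needs homogeneity, and a generic covector on a slice need not be
homogeneous or invariant under $\Delta_y$. The main new step is to use a generic invariant
polynomial of high degree instead, and to keep only the monodromy invariants of its
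vanishing cycles. The resulting modules are not irreducible, but they are unitriangular
with respect to the irreducible ones.

\section{Graded Hecke algebras and sheaves with a fixed central character}
\label{sec:setup}

Let $G$ be a complex reductive group, not necessarily connected, with nilpotent cone
$\mf g_N$. The group $\tilde G = G \times \C^\times$ acts on $\mf g_N$ by
$(g,t) x = t^{-2} \mathrm{Ad}(g) x$. For a group $H$ we write $\Hom_H^*$ for the sum of the
morphism spaces of all degrees in the equivariant derived category \cite{BeLu}, with
complex coefficients.

A cuspidal (quasi-)support $c$ for $G$ determines a (twisted) graded Hecke algebra
$\HH (G,c)$ with a central variable $\mathbf r$ \cite{Lus1,AMS}. It also determines a
smooth $\tilde G$-variety $\dot{\mf g}_c$ with an equivariant local system $\dot{\mc E}$
and an equivariant map $\mathrm{pr} : \dot{\mf g}_c \to \mf g_N$. Put
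$\mc K_c = \mathrm{pr}_! \dot{\mc E}$.

\begin{thm}\label{thm:global} \textup{\cite[Theorems A and C]{Sol1}}\\
There is a natural isomorphism $\HH (G,c) \cong \End^*_{\tilde G}(\mc K_c)$. The category
$\mc D^b_{\tilde G}(\mf g_N)$ is the orthogonal direct sum, over the conjugacy classes of
$c$, of the thick subcategories generated by the $\mc K_c$.
\end{thm}

We call these subcategories blocks. With $\mc K = \bigoplus_c \mc K_c$ we have
$\End^*_{\tilde G}(\mc K) = \bigoplus_c \HH (G,c)$. All nonzero specializations of
$\mathbf r$ give isomorphic algebras, by scaling, and we put
\[
\HH = \bigoplus\nolimits_c \HH (G,c) / (\mathbf r + 1/2) .
\]
Fix a semisimple $\sigma \in \mf g$ and write $s = (\sigma,-1/2) \in \Lie (\tilde G)$. Let
$\Mod_\sigma (\HH)$ be the category of finite dimensional modules on which the maximal
ideal of $s$ in $H^*_{\tilde G}(\pt)$ acts nilpotently. Every irreducible module lies in
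such a category, and there are no extensions between different ones.

Let $K$ and $V$ be as in the introduction and put $\tilde K = K \times \C^\times$. The
group $K$ has finitely many orbits $\mc O_y$ on $V$ \cite[\S 5.4]{KaLu}. Let
$T \subset \tilde G$ be the smallest torus with $s \in \Lie (T)$. It is central in
$\tilde K$, it surjects onto $\C^\times$, and $V = (\mf g_N)^T$. Let $\mc L_c$ be the
direct image with compact supports of the restriction of $\dot{\mc E}$ to
$(\dot{\mf g}_c)^T$. We put
\[
\mc L = \bigoplus\nolimits_c \mc L_c , \qquad A = \End^*_K (\mc L) .
\]
Let $\Lambda$ be the set of pairs $\alpha = (y,\rho)$, where $y$ runs through
representatives for the orbits and $\rho \in \Irr (\pi_0 (K_y))$. The complexes
$\mc P_\alpha = \IC (\mc O_y,\rho)$ are the simple $K$-equivariant perverse sheaves on $V$.
The complex $\mc L$ is semisimple, and a shift of every $\mc P_\alpha$ occurs in it
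\cite{Lus3}, \cite[Theorem 4.2]{Sol2}. Hence the irreducible modules in the category
$\Mod_0 (A)$, of finite dimensional modules on which $H_K^{>0}(\pt)$ acts nilpotently, are
the multiplicity spaces
\[
L_\alpha = \bigoplus\nolimits_n \Hom \big( \mc P_\alpha , {}^p H^n (\mc L) \big)
\qquad \alpha \in \Lambda ,
\]
see \cite[\S 8.6]{ChGi} and \cite[Lemma 2.2]{Sol3}. For a single $c$, part (a) of the next
result is due to Lusztig \cite{Lus3} and Solleveld \cite[Theorems A and B]{Sol2}. We go
through the argument because we also need part (b). Write $R = H_T^* (\pt)$.

\begin{prop}\label{prop:loc}
\enuma{
\item There is an equivalence $\Mod_\sigma (\HH) \cong \Mod_0 (A)$. It identifies the
Ext-groups over $\HH$ with those over $A$.
\item Let $i : Y \to \mf g_N$ be a closed $T$-stable subvariety. The equivalence sends
$\C_s \otimes_R H_T^* (Y, i^! \mc K)$ to $H^* (Y \cap V, i^! \mc L)$, compatibly with the
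action of any finite subgroup of $K$ that stabilizes $Y$.
}
\end{prop}
\begin{proof}
Restriction from $\tilde G$ to $\tilde K$ does not change the completion of
$\End^* (\mc K)$ at $s$ \cite[Proposition 2.3]{Sol2}. Indeed, for the identity components
it amounts to extension of scalars from $H^*_{\tilde G^\circ}(\pt)$ to
$H^*_{\tilde K^\circ}(\pt)$, and these rings have the same completion. Then one takes
invariants under $K / K^\circ$, which is the stabilizer in $G / G^\circ$ of the
$G^\circ$-class of $\sigma$.

Restriction to $T$-fixed points gives a morphism $\mc K \to \mc L$. Its cone is a direct
image with compact supports from a variety without $T$-fixed points. By the localization
theorem, the identity of the cone is killed by an element of $H^*_{\tilde K}(\pt)$ that
does not vanish at $s$. So after completion at $s$ we may replace $\mc K$ by $\mc L$, both
in $\End^*_{\tilde K}$ and in $H_T^* (Y, i^! \,\cdot\,)$.

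Choose characters $\chi_1,\ldots,\chi_t$ of $\tilde K$ whose restrictions form a basis of
$X^* (T) \otimes \mathbb Q$, with $\chi_1$ the projection to $\C^\times$. Let $K'$ be their
common kernel and put $T_1 = (T \cap K)^\circ$. Then $K' \times T \to \tilde K$ and
$K' \times T_1 \to K$ are surjective with finite kernels, and $T$ acts trivially on $V$.
As $\mc L$ is semisimple, it is inflated from $K'$. With $A' = \End^*_{K'}(\mc L)$ we find
\begin{gather*}
\End^*_{\tilde K}(\mc L) = A' \otimes \C [\Lie (T)] , \qquad
A = A' \otimes \C [\Lie (T_1)] ,\\
H_T^* (Y, i^! \mc L) = H^* (Y \cap V, i^! \mc L) \otimes R .
\end{gather*}
The equation $\mathbf r = -1/2$ cuts out $s + \Lie (T_1)$ in $\Lie (T)$. Translation by $s$
therefore identifies the completion of $\HH$ at $s$ with the completion of $A$ at $0$, and
it matches the modules in (b). Both algebras are finite over Noetherian central subrings,
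so completion does not change the Ext-groups between these modules.
\end{proof}

From now on we identify the two categories. The standard module with parameter $(y,\rho)$
is $\Hom_{\pi_0 (K_y)} (\rho, H^* (i_y^! \mc L))$ \cite[Theorem C]{Sol2}. Since $\mathbf r$
is specialized to a negative number, these are the standard modules of the Langlands
classification \cite[Proposition 3.8]{Sol3}.

\section{Weights and projective resolutions}
\label{sec:weights}

We start with the transversal slices. For $y \in V$ choose an $\mf{sl}_2$-triple
$(y,h,y^-)$ with $h \in \mf k$ and $[\sigma,y^-] = y^-$ \cite[\S 2.4]{KaLu}. Its
centralizer $K_y^{\red}$ in $K$ is a maximal reductive subgroup of $K_y$. It acts linearly
on
\[
S_y = y + \big( V \cap \ker \mathrm{ad}(y^-) \big) ,
\]
regarded as a vector space with origin $y$.

\begin{lem}\label{lem:slice}
There is a central cocharacter $\lambda$ of $K_y^{\red}$ with only positive weights on
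$S_y$. The action map $K \times S_y \to V$ is smooth. Every orbit that meets $S_y$ has $y$
in its closure, and $S_y \cap \overline{\mc O_y} = \{y\}$.
\end{lem}
\begin{proof}
Take a cocharacter $t \mapsto (\tau (t),t^e)$ of $T$ with $e > 0$. Then $\tau$ is central
in $K$ and acts on $V$ by $t^{2e}$. The cocharacter $\lambda (t) = \tau (t) t^{-e h}$ fixes
the triple. It acts on a vector of $h$-weight $j$ in $V$ with weight $e (2 - j)$, and
$j \leq 0$ on $\ker \mathrm{ad}(y^-)$. By $\mf{sl}_2$-theory
$V = [\mf k,y] \oplus (V \cap \ker \mathrm{ad}(y^-))$. So the action map is smooth at
$(1,y)$, and $y$ is isolated in $S_y \cap \mc O_y$. All claims follow, because $\lambda$
contracts $S_y$ to $y$.
\end{proof}

We use mixed Hodge modules \cite{Sai}. By a Hodge complex we mean a complex obtained from
an equivariant mixed Hodge module by equivariant sheaf operations. Equivariant cohomology
is computed on algebraic approximations of the Borel construction, so it carries mixed
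Hodge structures and the usual weight estimates apply.

A Hodge complex is called \emph{pure} if its $n$-th perverse cohomology is pure of weight
$n$, for all $n$. A graded vector space with a weight filtration is called pure if its
degree $n$ part has weight $n$. The operation $[2](1)$ changes neither purity nor the
difference between degree and weight, and we will often suppress it. Pure complexes are
semisimple. Every $\mc P_\alpha$ is a shifted summand of a pure complex, namely of the
intersection complex of $\mc O_y$ with the regular representation of $\pi_0 (K_y)$.

\begin{lem}\label{lem:pure}
Let $Q,Q'$ be pure $K$-equivariant Hodge complexes on $V$. Then all stalks and costalks of
$Q$ are pure, and $\Hom_K^* (Q,Q')$ is pure.
\end{lem}
\begin{proof}
By Lemma \ref{lem:slice}, $Q|_{S_y}$ is pure and $H^n (S_y,Q) = H^n (i_y^* Q)$. The left
side has weights $\geq n$ and the right side has weights $\leq n$. The costalks are handled
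by duality.

Filtering $V$ by orbits, we see that $\Hom^n_K (Q,Q')$ is an iterated extension of
subquotients of the groups $\Hom^n_K (i^* Q, i^! Q')$, for the inclusions $i$ of the
orbits. For $\mc O_y$, that group is the abutment of a spectral sequence which starts with
the $\pi_0 (K_y)$-invariants in
\[
H^*_{K_y^\circ}(\pt) \otimes \Hom \big( H^* (i_y^* Q), H^* (i_y^! Q') \big) ,
\]
up to a power of $[2](1)$. Both factors are pure.
\end{proof}

Consider a cohomological functor $\Psi = \bigoplus_n \Psi^n$ from $\mc D^b_K (V)$ to vector
spaces, which is built from sheaf operations and from taking a multiplicity space for a
finite group. On Hodge complexes it takes values in spaces with a weight filtration. We
say that $\Psi$ is pure if $\Psi (Q)$ is pure for every pure $Q$. By functoriality
$\Psi (\mc L)$ is an $A$-module.

Let $\Delta$ be a finite group, $U$ a smooth affine $K \times \Delta$-variety of pure
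dimension $d$, and $m : U \to V$ a $K$-equivariant, $\Delta$-invariant map. Let $\mc J[d]$
be an equivariant mixed Hodge module on $U$. For $\rho \in \Irr (\Delta)$ we put
$\mc F = \Hom_\Delta (\rho^\vee, m_! \mc J)$, so that
$\Hom^*_K (\mc F,Q) = \Hom_\Delta (\rho, \Hom^*_K (m_! \mc J,Q))$.

\begin{thm}\label{thm:res}
Suppose that the functors $\Hom_K^* (\mc F,\cdot)$ and $\Psi$ are pure. Then
\[
\Ext^i_A \big( \Hom^*_K (\mc F,\mc L), \Psi (\mc L) \big) \cong
\bigoplus\nolimits_n \gr^W_{n-i} \Psi^n (\mc F) .
\]
\end{thm}
\begin{proof}
Embed $U$ equivariantly as a closed subset of a linear representation $E$, and let
$\bar U$ be the closure of the graph of $m$ in $\mathbb P (E \oplus \C) \times V$. The
projection $\bar m : \bar U \to V$ is projective. The open embedding
$\jmath : U \to \bar U$ is affine, so $\jmath_! \mc J [d]$ is an equivariant mixed Hodge
module. Put
\[
C^p = \Hom_\Delta \big( \rho^\vee, \bar m_* \gr^W_{d-p} (\jmath_! \mc J [d]) \big) [p-d] .
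\]
These are summands of pure complexes, and almost all of them vanish. The weight filtration
gives a finite filtration of $\mc F$ with graded pieces $C^p [-p]$. Its connecting
morphisms form a complex $\cdots \to C^p \to C^{p+1} \to \cdots$.

For a pure $Q$ we obtain a spectral sequence, compatible with weights,
\[
E_1^{-p,q} = \Hom_K^q (C^p,Q) \Longrightarrow \Hom_K^{q-p}(\mc F,Q) .
\]
By Lemma \ref{lem:pure}, $E_1^{-p,q}$ has weight $q$. Hence it degenerates at $E_2$, and
$E_2^{-p,q} = \gr^W_q \Hom_K^{q-p}(\mc F,Q)$. By assumption this vanishes for $p \neq 0$.
The spectral sequence is natural in $Q$, so the same holds for sums of shifted summands of
pure complexes, and in particular for $\mc L$. Thus the bounded complex of $A$-modules
\[
P_p = \Hom^*_K (C^p,\mc L)
\]
has homology only in degree $0$, where it is $\Hom_K^* (\mc F,\mc L)$.

Every $C^p$ is a summand of a finite sum of shifts of $\mc L$. Therefore $P_p$ is
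projective and $\Hom_A (P_p, \Psi (\mc L)) = \Psi (C^p)$. So the desired Ext-groups are the
cohomology of the complex $\Psi (C^\bullet)$. That complex is the first page of the
spectral sequence
\[
E_1^{p,q} = \Psi^q (C^p) \Longrightarrow \Psi^{p+q}(\mc F) .
\]
Again $E_1^{p,q}$ has weight $q$, so $E_2^{i,q} = \gr^W_q \Psi^{i+q}(\mc F)$.
\end{proof}

\section{Semisimple modules from Milnor fibres}
\label{sec:milnor}

Fix $y \in V$, abbreviate $S = S_y$, and let $\lambda$ be as in Lemma \ref{lem:slice}.
Choose a finite subgroup $\Gamma \subset K_y^{\red}$ that meets every connected component.

\begin{lem}\label{lem:bertini}
There exist $N > 0$ and a $\Gamma$-invariant polynomial $f_y$ on $S$, homogeneous of degree
$N$ for $\lambda$, such that
\begin{equation}\label{eq:smooth}
K \times (S \setminus \{y\}) \to V \times \C , \qquad (k,u) \mapsto (k u, f_y (u))
\end{equation}
is smooth.
\end{lem}
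\begin{proof}
If $S$ is a point, we take $f_y = 0$. Otherwise let $N$ be a common multiple of the degrees
of a set of homogeneous generators of $\C [S]^\Gamma$. The invariants of degree $N$ have no
common zero except $y$. By Lemma \ref{lem:slice}, $S \setminus \{y\}$ is a finite union of
smooth $\lambda$-stable varieties $S \cap \mc O$. By Bertini's theorem, the restriction of
a generic invariant $f_y$ of degree $N$ to each of them has no critical point on
$f_y^{-1}(0)$. By Euler's identity it has no other critical points either. As $S$ is
transversal to the orbits, this is the smoothness of \eqref{eq:smooth}.
\end{proof}

We fix any such $f_y$. Put $S^0 = f_y^{-1}(0)$ and $S^1 = f_y^{-1}(1)$, and let
$j : S \setminus S^1 \to S$ be the inclusion. Let $\mu_N$ be the group of $N$-th roots of
unity, acting via $\lambda$. The finite group $\Delta_y = \Gamma \lambda (\mu_N)$ preserves
$f_y$. It surjects onto $\pi_0 (K_y)$, and $\lambda (\mu_N)$ lies in the kernel. For
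$\alpha = (y,\rho) \in \Lambda$ we define functors on $\mc D^b_K (V)$ by
\begin{align*}
\Phi_\alpha (Q) & = \Hom_{\Delta_y} \big( \rho, H^* (S,S^1 ; Q) \big) ,\\
\Phi^c_\alpha (Q) & = \Hom_{\Delta_y} \big( \rho, H^*_c (S, j_* \C \otimes Q|_S) \big) .
\end{align*}
Let $m : K \times S \to V$ be the action map. With $\Delta_y$ acting on $K \times S$ by
$\delta (k,u) = (k \delta^{-1},\delta u)$, we put
\[
\mc F_\alpha = \Hom_{\Delta_y} \big( \rho^\vee, m_! (\C_K \boxtimes j_* \C) \big) .
\]

\begin{prop}\label{prop:milnor}
\enuma{
\item Up to powers of $[2](1)$, $\Phi_\alpha (Q) = \Hom^*_K (\mc F_\alpha,Q)$, and
$\Phi^c_\alpha (Q)$ is dual to $\Phi_{(y,\rho^\vee)}(DQ)$, where $D$ is Verdier duality.
\item If $Q$ is perverse, then $\Phi_\alpha (Q)$ is concentrated in a single degree, which
does not depend on $Q$. The same holds for $\Phi^c_\alpha$.
\item The functors $\Phi_\alpha$ and $\Phi^c_\alpha$ are pure.
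}
\end{prop}
\begin{proof}
(a) Let $\iota$ be the inclusion in $S$ of $S^1$ or of $S^0 \setminus \{y\}$. By the
smoothness of \eqref{eq:smooth}
\begin{equation}\label{eq:nonchar}
\iota^! (Q|_S) = \iota^* (Q|_S) [-2](-1) .
\end{equation}
From the triangle $\C_{S^1}[-2](-1) \to \C_S \to j_* \C$ and \eqref{eq:nonchar} we get
$\Hom^* (j_* \C, Q|_S) = H^* (S,S^1;Q)$. As $m$ is smooth, the first claim follows by
adjunction. The second follows from
$D (j_* \C \otimes Q|_S) = R\mc Hom (j_* \C, D(Q|_S))$. In view of this duality, it suffices
to prove (b) and (c) for $\Phi_\alpha$.

(b) The complex $Q' = Q|_S [-\dim \mc O_y]$ is perverse, so its vanishing cycles
$\phi_{f_y}(Q')[-1]$ are perverse as well \cite[\S 10.3]{KaSch}. Away from $y$, the pullback
of $Q|_S$ to $K \times S$ is the pullback of $Q \boxtimes \C$ along the smooth map
\eqref{eq:smooth}, and $f_y$ is the coordinate on the factor $\C$. Hence the vanishing
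cycles are supported at $y$, and their stalk lies in degree $0$.

This stalk equals the stalk at $y$ of $R\Gamma_{\{\Re f_y \leq 0\}} Q'$. The latter complex
is equivariant for the contracting action of $\lambda (\mathbb R_{>0})$, so its stalk at
$y$ is its global cohomology $H^* (S, \{\Re f_y > 0\} ; Q')$. By means of $\lambda$, the set
$\{\Re f_y > 0\}$ is the product of $S^1$ and a half-plane, compatibly with $Q'$. So the
stalk is $H^* (S,S^1;Q')$.

(c) Let $Q$ be pure. Since $\rho$ is trivial on $\mu_N$, it suffices to prove that
$H^* (S,S^1;Q)^{\mu_N}$ is pure. The space $H^* (S,Q)$ is pure by Lemma \ref{lem:pure}, and
$\mu_N$ acts trivially on it. By the long exact sequence of the pair, it remains to show
that
\[
I^n = \mathrm{coker} \big( H^n (S,Q) \to H^n (S^1,Q)^{\mu_N} \big)
\]
has weight $n+1$. We use equivariant cohomology for $\C^\times$, acting via $\lambda$. As
$S \setminus S^0 = \C^\times \times^{\mu_N} S^1$, we have
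$H^n (S^1,Q)^{\mu_N} = H^n_{\C^\times}(S \setminus S^0,Q)$. The restriction map from
$H^n_{\C^\times}(S,Q)$ to this space factors through $H^n (S,Q)$. Hence $I^n$ is a
subquotient of $H^{n+1}_{\C^\times}(S^0, \iota_0^! (Q|_S))$, where $\iota_0 : S^0 \to S$ is
the inclusion.

That group lies in an exact sequence between
\[
H^{n+1}_{\C^\times} \big( \{y\}, i_y^! (Q|_S) \big) \quad \text{and} \quad
H^{n+1}_{\C^\times} \big( S^0 \setminus \{y\}, \iota^! (Q|_S) \big) .
\]
The first has weight $n+1$, because the costalk is pure. By \eqref{eq:nonchar} the complex
$\iota^! (Q|_S)$ is pure. Moreover $\C^\times$ acts on $S^0 \setminus \{y\}$ with finite
stabilizers and projective quotient. So the second group has weight $n+1$ as well.
\end{proof}

For the constant sheaf, part (c) is contained in Steenbrink's description of the Milnor
fibre of a quasi-homogeneous singularity \cite{Ste}. We order $\Lambda$ by increasing
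dimension of the orbits, and we define
\[
M(\alpha,\gamma) = \dim \Phi_\alpha (\mc P_\gamma) \qquad \alpha,\gamma \in \Lambda .
\]

\begin{cor}\label{cor:ss}
The matrix $M$ is upper unitriangular, and as $A$-modules
\[
\Phi_\alpha (\mc L) \cong \Phi^c_\alpha (\mc L) \cong
\bigoplus\nolimits_{\gamma \in \Lambda} L_\gamma^{\oplus M(\alpha,\gamma)} .
\]
\end{cor}
\begin{proof}
Write $\alpha = (y,\rho)$ and $\gamma = (z,\rho')$. If $y \notin \overline{\mc O_z}$, then
$\mc P_\gamma$ vanishes on $S_y$. If $z = y$, then its restriction to $S_y$ is a shift of
the skyscraper sheaf at $y$ with fibre $\rho'$. As $y \notin S^1$, we find
$M(\alpha,\gamma) = \dim \Hom (\rho,\rho')$ in that case. Hence $M$ is upper unitriangular.

Decompose $\mc L$ into shifts of the $\mc P_\gamma$. An element of $A$ is a sum of
components $\mc P_\gamma \to \mc P_\delta [n]$ with $n \geq 0$. Those with $n = 0$ are
scalars, and vanish unless $\gamma = \delta$. By Proposition \ref{prop:milnor}.b, those with
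$n > 0$ are killed by $\Phi_\alpha$ and by $\Phi_\alpha^c$. Thus
$\Phi_\alpha (\mc L) \cong \bigoplus_\gamma \Phi_\alpha (\mc P_\gamma) \otimes L_\gamma$, and
likewise for $\Phi^c_\alpha$. Finally, $D \mc P_\gamma$ and $\rho^\vee$ are the complex
conjugates of $\mc P_\gamma$ and $\rho$. So Proposition \ref{prop:milnor}.a gives
$\dim \Phi^c_\alpha (\mc P_\gamma) = M(\alpha,\gamma)$.
\end{proof}

\section{Extensions between irreducible modules}
\label{sec:irr}

Recall the pair $(Z_{y,z},\partial Z_{y,z})$ and the matrices $B_i$ from the introduction.
The group $\Delta_y \times \Delta_z$ acts on this pair by
$(\delta,\delta')(k,u) = (\delta' k \delta^{-1}, \delta u)$.

\begin{thm}\label{thm:main}
Put $E_i (\alpha,\beta) = \dim \Ext^i_\HH (L_\alpha,L_\beta)$ for
$\alpha,\beta \in \Lambda$. Then
\[
B_i = M E_i M^T \qquad \text{for all } i \geq 0 ,
\]
and $M$ is the unique upper unitriangular matrix with $B_0 = M M^T$.
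\end{thm}
\begin{proof}
Let $\alpha = (y,\rho)$ and $\beta = (z,\rho')$. By Proposition \ref{prop:milnor} we may
apply Theorem \ref{thm:res} to $\mc F_\alpha$ and $\Phi^c_\beta$. It gives
\begin{equation}\label{eq:NN}
\Ext^i_A \big( \Phi_\alpha (\mc L), \Phi^c_\beta (\mc L) \big) \cong
\bigoplus\nolimits_n \gr^W_{n-i} \Phi_\beta^{c,n}(\mc F_\alpha) .
\end{equation}
By Corollary \ref{cor:ss} and Proposition \ref{prop:loc}.a, the left side has dimension
$(M E_i M^T)(\alpha,\beta)$.

The variety $Z = Z_{y,z}$ is the fibre product of $K \times S_y$ and $S_z$ over $V$. The
maps from $K \times S_y$ and from $K \times S_y^1$ to $V$ are smooth. Hence $Z$ is smooth of
some pure dimension $d$, and $\partial Z$ is the union of two smooth divisors that meet
transversally (either may be empty). Let $j_Z : Z \setminus \partial Z \to Z$ be the
inclusion. By transversality, $j_{Z*} \C$ is the tensor product of the pullbacks of the
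complexes $j_* \C$ on $S_y$ and on $S_z$. Base change and the projection formula now yield
\[
\Phi^c_\beta (\mc F_\alpha) = \Hom_{\Delta_y \times \Delta_z} \big(
\rho^\vee \boxtimes \rho' , H^*_c (Z, j_{Z*} \C) \big) .
\]
The dual of $H^n_c (Z,j_{Z*}\C)$ is $H^{2d-n}(Z,\partial Z)(d)$. Under this duality the
part of weight $n-i$ corresponds to the part of weight $2d-n+i$ of
$H^{2d-n}(Z,\partial Z)$. So the right side of \eqref{eq:NN} has dimension
$B_i (\alpha,\beta)$.

By Schur's lemma $E_0$ is the identity matrix, so $B_0 = M M^T$. If also $B_0 = M' M'^T$
with $M'$ upper unitriangular, then $M'^{-1} M$ is orthogonal and upper unitriangular.
Hence $M' = M$.
\end{proof}

The matrices $B_i$ and $M$ depend on the polynomials $f_y$, but by the theorem
$M^{-1} B_i (M^{-1})^T$ does not.

\begin{ex}
Take $G = PGL_2 (\C)$ and $\sigma$ such that $V = \C$, with the scaling action of
$K = \C^\times$. The slices are $S_0 = \C$, on which we may take $f_0 (u) = u$, and
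$S_1 = \{1\}$. Then $Z_{1,1}$ is a point with empty boundary. Next
$Z_{0,0} = \C^\times \times \C$ has boundary $\{u = 1\} \cup \{ku = 1\}$, and its relative
cohomology is onedimensional, of degree $2$ and weight $2$. The two remaining pairs are
isomorphic to $(\C^\times,\{1\})$, with onedimensional cohomology of degree $1$ and weight
$2$. Thus $M$ is the identity. We recover that the trivial and the Steinberg representation
of $SL_2 (F)$ have a onedimensional $\Ext^1$ in either direction, and no higher
self-extensions.
\end{ex}

\section{Parabolically induced modules}
\label{sec:ind}

In this section $G$ is connected. Let $\xi = (P,L,y)$ be an induction datum, as defined in
the introduction. Put $A_\xi = \pi_0 (K_y \cap L)$, and let $\Delta \subset K_y \cap L$ be a
finite subgroup that surjects onto it. Each $\rho \in \Irr (A_\xi)$ occurs in the standard
module at $(y,\sigma)$ of $\HH (L,c)$ for exactly one class of cuspidal supports $c$ for $L$
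\cite[Proposition 3.7]{AMS}. Let $E^L_{y,\rho}$ be the multiplicity space. We regard
$\HH (L,c)$ as the parabolic subalgebra of $\HH (G,c)$ determined by $P$, and we put
\[
I(\xi,\rho) = \HH (G,c) \otimes_{\HH (L,c)} E^L_{y,\rho} .
\]
Every irreducible essentially tempered $\HH (L,c)$-module with $\mathbf r = -1/2$ is of the
form $E^L_{y,\rho}$, with $y$ in the open orbit \cite[Lemmas 3.2, 3.6 and Theorem
3.7]{Sol3}. No positivity with respect to $P$ is imposed.

\begin{prop}\label{prop:indgeom}
$I(\xi,\rho) \cong \Hom_{A_\xi} \big( \rho, H^* (Y_\xi^+, i^! \mc L) \big)$.
\end{prop}
\begin{proof}
Let $\Ind : \mc D^b_{\tilde L}(\mf l_N) \to \mc D^b_{\tilde G}(\mf g_N)$ be parabolic
induction: pull back to $\mf l_N + \mf n$, induce the equivariance, and push forward along
$G \times^P (\mf l_N + \mf n) \to \mf g_N$. We have
$\dot{\mf g}_c = G \times^P (\dot{\mf l}_c \times \mf n)$, so $\Ind (\mc K^L_c) = \mc K_c$.

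We check that the resulting graded homomorphism $\theta : \HH (L,c) \to \HH (G,c)$ is the
standard inclusion. It is the identity on the polynomial subalgebra, which acts by cup
product with $H^*_{\tilde L}(\dot{\mf l}_c) = H^*_{\tilde G}(\dot{\mf g}_c)$. For a simple
root $a$ of $\HH (L,c)$ with reflection $s_a$, both $N_{s_a}$ and $\theta (N_{s_a})$ satisfy
\[
N_{s_a} p - s_a (p) N_{s_a} = k_a \mathbf r \, (p - s_a (p)) / a
\]
for all polynomials $p$. Their difference $x$ lies in the group algebra and satisfies
$x p = s_a (p) x$. Reduction modulo $\mathbf r$ shows that $x$ is a multiple of $N_{s_a}$.
As $k_a \neq 0$ \cite[\S 2]{Lus1}, this forces $x = 0$.

For $\mc F \in \mc D^b_{\tilde L}(\mf l_N)$ we thus have a natural map
\begin{equation}\label{eq:devissage}
\HH (G,c) \otimes_{\HH (L,c)} \Hom^*_{\tilde L}(\mc F,\mc K^L_c) \to
\Hom^*_{\tilde G}(\Ind \, \mc F, \mc K) .
\end{equation}
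It is bijective for $\mc F = \mc K_c^L$, by Theorem \ref{thm:global}. Both sides are
cohomological in $\mc F$, because $\HH (G,c)$ is free over $\HH (L,c)$. So
\eqref{eq:devissage} is bijective on the entire block of $c$.

Let $\mc F_0$ be the direct image with compact supports of the constant sheaf along the
orbit map $\tilde L / T \to \mf l_N$ of $y$. It has commuting actions of $R$ and $\Delta$,
and we take $\mc F = \Hom_\Delta (\rho^\vee,\mc F_0)$. For any cuspidal support $c'$ for
$L$, up to a shift
\[
\Hom^*_{\tilde L}(\mc F,\mc K^L_{c'}) =
\Hom_\Delta \big( \rho, H_T^* (i_y^! \mc K^L_{c'}) \big) .
\]
This is a free $R$-module \cite[Proposition 8.6]{Lus1}. Its fibre at $s$ is $E^L_{y,\rho}$
for $c' = c$, and zero otherwise. Hence $\mc F$ lies in the block of $c$.

Further, $\Ind \, \mc F_0$ is the direct image with compact supports of the constant sheaf
on $\tilde G \times^{TN} (y + \mf n)$. So the right side of \eqref{eq:devissage} is
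$\Hom_\Delta (\rho, H_T^* (y + \mf n, i^! \mc K))$, up to a shift. Now specialize the
$R$-linear isomorphism \eqref{eq:devissage} at $s$ and apply Proposition \ref{prop:loc}.b,
noting that $(y + \mf n) \cap V = Y_\xi^+$.
\end{proof}

The next lemma is an instance of Braden's hyperbolic localization. For $GL_n$ that
technique was applied to the standard intertwining operators in \cite{Dro}.

\begin{lem}\label{lem:braden}
For $Q \in \mc D^b_K (V)$ there is a natural $\Delta$-equivariant isomorphism
\[
H^* (Y_\xi^+, i^! Q) \cong H^*_c (Y_\xi^-, Q) [-2d](-d) , \qquad d = \dim (V \cap \mf l) .
\]
Both sides are pure functors of $Q$.
\end{lem}
\begin{proof}
Put $Y = y + V \cap \mf n + V \cap \bar{\mf n}$. As the $K \cap L$-orbit of $y$ is open in
$V \cap \mf l$, the action map $(K \cap L) \times Y \to V$ is smooth. So
$i_Y^! Q = Q|_Y [-2d](-d)$. A central cocharacter of $L$ with positive weights on $\mf n$
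acts on $Y$ with the single fixed point $y$, with attracting set $Y_\xi^+$ and repelling
set $Y_\xi^-$. By \cite[Theorem 1]{Bra} the natural map
\[
H^*_{Y_\xi^+}(Y,Q) \to H^*_{\{y\}}(Y_\xi^-,Q) \to H^*_c (Y_\xi^-,Q)
\]
is bijective. It respects mixed Hodge structures. For pure $Q$ and in degree $n$, its
source has weights $\geq n$ and its target has weights $\leq n$.
\end{proof}

For a second induction datum $\eta$, the stabilizers of the two base points act on
\[
X_{\xi,\eta} = \{ (k,u) \in K \times Y^+_\eta : k u \in Y_\xi^- \}
\]
by $(\delta,\delta')(k,u) = (\delta k \delta'^{-1},\delta' u)$. On cohomology this gives an
action of $A_\xi \times A_\eta$.

\begin{thm}\label{thm:ind}
For $\rho \in \Irr (A_\xi)$, $\rho' \in \Irr (A_\eta)$ and $i \geq 0$:
\[
\Ext^i_\HH \big( I(\eta,\rho'), I(\xi,\rho) \big) \cong \Hom_{A_\xi \times A_\eta} \Big(
\rho \boxtimes \rho'^\vee , \bigoplus\nolimits_n \gr^W_{n-i} H^n_c (X_{\xi,\eta}) \Big) .
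\]
\end{thm}
\begin{proof}
Let $m : K \times Y_\eta^+ \to V$ be the action map. Up to a power of $[2](1)$ we have
$\Hom^*_K (m_! \C,Q) = H^* (Y_\eta^+, i^! Q)$. Let $\mc F$ be the multiplicity space of
$\rho'^\vee$ in $m_! \C$, and put $\Psi = \Hom_{A_\xi}(\rho, H^*_c (Y_\xi^-,\cdot))$. By
Proposition \ref{prop:indgeom} and Lemma \ref{lem:braden}, $\Hom_K^* (\mc F,\cdot)$ and
$\Psi$ are pure, and they send $\mc L$ to $I(\eta,\rho')$ and $I(\xi,\rho)$. By base change
$H_c^* (Y_\xi^-, m_! \C) = H^*_c (X_{\xi,\eta})$. Now apply Theorem \ref{thm:res}.
\end{proof}

\begin{cor}\label{cor:crit}
The dimension of $\Hom_\HH (I(\eta,\triv),I(\xi,\triv))$ is at least the number of
$A_\xi \times A_\eta$-orbits of irreducible components of $X_{\xi,\eta}$ of maximal
dimension. The following are equivalent:
\begin{enumerate}[(i)]
\item $\Hom_\HH (I(\eta,\triv),I(\xi,\triv)) \neq 0$,
\item $\Ext^i_\HH (I(\eta,\triv),I(\xi,\triv)) \neq 0$ for some $i$,
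\item some $K$-orbit meets both $Y_\eta^+$ and $Y_\xi^-$.
\end{enumerate}
\end{cor}
\begin{proof}
Condition (iii) says that $X_{\xi,\eta}$ is nonempty. In that case its top cohomology with
compact supports is pure, and it is the permutation representation on the components of
maximal dimension. Otherwise all its cohomology vanishes.
\end{proof}

To see the standard modules in these terms, take $y \in V$ with its $\mf{sl}_2$-triple. The
element $\sigma + h/2$ is semisimple and commutes with the triple. Let $\nu$ be its real
part, put $L = Z_G (\nu)$, and let $\mf n$ be the sum of the positive eigenspaces of
$\mathrm{ad}(\nu)$.

\begin{lem}\label{lem:std}
The resulting triple $\xi = (P,L,y)$ is an induction datum, with $Y^+_\xi \subset \mc O_y$
and $A_\xi = \pi_0 (K_y)$. The module $I(\xi,\rho)$ is the standard module with parameter
$(y,\rho)$. For every $\eta$, the variety $X_{\xi,\eta}$ is smooth and equidimensional.
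\end{lem}
\begin{proof}
Let $\mf k_j$ and $V_j$ be the eigenspaces of $\mathrm{ad}(\nu)$. They are the spaces of
$h$-weight $2j$ and $2j+2$ in the $j$-eigenspace of $\mathrm{ad}(\sigma + h/2)$. Hence
$[\mf k_j,y] = V_j$ for $j \geq 0$. For $j = 0$ this says that $\xi$ is an induction datum.
For $j > 0$ it says that the $K \cap N$-orbit of $y$ is open in $Y_\xi^+$. Orbits of
unipotent groups on affine varieties are closed, so this orbit equals $Y_\xi^+$. Therefore
$H^* (Y_\xi^+,i^! \mc L)$ is a shift of $H^* (i_y^! \mc L)$. As $K_y^{\red} \subset L$, we
have $A_\xi = \pi_0 (K_y)$, and Proposition \ref{prop:indgeom} identifies $I(\xi,\rho)$.

The map $K \times Y_\xi^- \to V$ is smooth at $(1,y)$, hence everywhere by contraction.
Finally, $X_{\xi,\eta}$ is isomorphic to the preimage of $Y_\eta^+$ under this map.
\end{proof}

\section{Consequences for reductive $p$-adic groups}
\label{sec:padic}

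Let $\mc G(F)$ be a reductive group over a non-archimedean local field. We compute
Ext-groups in the category of all smooth complex representations. They vanish between
irreducible representations with different supercuspidal supports.

\begin{thm}\label{thm:padic}
Let $\pi,\pi'$ be irreducible $\mc G(F)$-representations with the same supercuspidal
support. Suppose that we are in one of the following cases:
\begin{itemize}
\item $\mc G(F)$ is a classical group, not necessarily quasi-split,
\item $\mc G(F)$ is an inner form of a general or special linear group,
\item $\mc G(F)$ is quasi-split and $\pi$ belongs to the principal series,
\item $\pi$ is unipotent.
\end{itemize}
Let $(G,\sigma)$ and $\alpha,\beta \in \Lambda$ be attached to $\pi,\pi'$ as in
\cite{Sol2}. Then $\dim \Ext^i_{\mc G(F)}(\pi,\pi')$ is the $(\alpha,\beta)$-entry of
$M^{-1} B_i (M^{-1})^T$.
\end{thm}
\begin{proof}
In these cases, the category of finite length representations whose constituents have the
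given supercuspidal support is equivalent to a direct summand of $\Mod_\sigma (\HH)$
\cite[Theorems B and E]{Sol2}. A Bernstein block is the module category of an algebra that
is finite over its Noetherian centre \cite{BeDe}. By the Artin--Rees lemma, Ext-groups
between finite length representations can therefore be computed in the finite length
category, and the same holds for $\HH$. Now apply Theorem \ref{thm:main}.
\end{proof}

Next let $\mc G$ be split, and consider Iwahori-spherical representations whose
infinitesimal character has compact part $u \in \mc G^\vee$. Assume that
$G = Z_{\mc G^\vee}(u)$ is connected. This holds if $u = 1$ or if $\mc G$ has connected
centre. The equivalence with graded Hecke algebra modules \cite{Lus2} is compatible with
parabolic induction, temperedness and standard modules, see \cite[\S 5--6]{Sol3}. Thus
Theorem \ref{thm:ind} computes the Ext-groups between representations induced from
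irreducible essentially tempered representations of Levi subgroups.

We apply this to the split group $SO_{2n+1}(F)$. Let $\delta [a,b]$ be the twist of the
Steinberg representation of $GL_{b-a+1}(F)$ with cuspidal support
$|\cdot|^a,\ldots,|\cdot|^b$. We denote normalized parabolic induction by $\times$ and
$\rtimes$.

\begin{thm}\label{thm:verma}
Let $k \geq 1$, $n = 6k^2$ and $m_i = 3i - 5/2$. The standard representations
\begin{align*}
\pi & = \prod\nolimits_{i=1}^k \delta [1-m_i, m_i+2] \times
\prod\nolimits_{i=1}^k \delta [-m_i,m_i+1] \rtimes 1 ,\\
\pi' & = \prod\nolimits_{i=1}^k \big( \delta [-m_i-1,m_i+2] \times \delta [1-m_i,m_i] \big)
\rtimes 1
\end{align*}
of $SO_{2n+1}(F)$ satisfy $\dim \Hom (\pi',\pi) \geq 2^k$.
\end{thm}
\begin{proof}
Here $G = Sp(E)$. Let $E_j$ be the eigenspaces of $\sigma$ on $E$. An element $x \in V$
maps $E_j$ to $E_{j-1}$, so it determines a multiset of segments, stable under negation.
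This multiset determines the $K$-orbit of $x$ \cite{DeWe}. If no segment equals its own
negative, then $K_x^{\red}$ is a product of general linear groups, so $K_x$ is connected.

Let $y$ and $y'$ be given by the segments in $\pi$ and in $\pi'$, together with their
negatives. Let $\xi$ and $\eta$ be the corresponding data from Lemma \ref{lem:std}. Then
$A_\xi$ and $A_\eta$ are trivial, and $\pi,\pi'$ correspond to
$I(\xi,\triv), I(\eta,\triv)$. The smooth equidimensional variety $X_{\xi,\eta}$ surjects
onto $Y_\xi^- \cap \mc O_{y'}$. By Corollary \ref{cor:crit} it suffices to show that the
latter has at least $2^k$ connected components.

We separate them with the two families of maximal isotropic subspaces of an
even-dimensional quadratic space, which are also the cause of the branching of nilpotent
orbit closures in \cite{KrPr}. For $m \in 1/2 + \Z_{\geq 0}$, every $x \in V$ defines a
symmetric form
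\[
q_m (x)(w,w') = \langle x^{2m} w, w' \rangle \quad \text{on } E_m .
\]

\emph{Step 1: a single value $m = m_i$.} Consider the symplectic space with basis $u_j$
$(1-m \leq j \leq m+2)$, $v_j$ $(-m \leq j \leq m+1)$ and dual vectors $u^*_{-j}, v^*_{-j}$,
where $\langle u_j,u^*_{-j} \rangle = \langle v_j,v^*_{-j} \rangle = 1$. The subscript is
the eigenvalue of $\sigma$. The element $y$ lowers subscripts by one, with a minus sign on
the starred vectors. The element $\nu$ acts on $u,v,v^*,u^*$ by $3/2, 1/2, -1/2, -3/2$.
For vectors $a,b$ define $z(a,b) \in \mf g$ by
$w \mapsto \langle w,a \rangle b + \langle w,b \rangle a$. The elements
\[
x_+ = y + z(u^*_{m-1}, v^*_{-m}) , \qquad
x_- = y + z(u^*_{m-1}, v_{-m}) + z(v^*_m, v^*_{-m-1})
\]
lie in $Y_\xi^-$. On $E_m$, which has basis $u_m,v_m,v_m^*$, the $2m$-th powers act as
follows:
\[
\begin{array}{c|ccc}
 & u_m & v_m & v_m^* \\ \hline
y & 0 & v_{-m} & -v^*_{-m} \\
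x_+ & v^*_{-m} & v_{-m} + u^*_{-m} & -v^*_{-m} \\
x_- & v_{-m} & v_{-m} & -v^*_{-m} - u^*_{-m}
\end{array}
\]
For both $x_\pm$, the string that starts with $u_{m+2}$ ends with $\pm v^*_{-m-1}$. So the
segment $[-m-1,m+2]$ occurs, and hence also its negative. Further $x_\pm^{2m-1}$ is
injective on $E_m$, while $x_\pm^{2m}$ has rank $2$ there. So the remaining segments are
$[1-m,m]$ and its negative. Thus $x_\pm \in \mc O_{y'}$.

For $x \in \{y,x_+,x_-\}$ the quadratic space $E_m / \ker q_m (x)$ is a plane with
isotropic lines spanned by $v_m$ and $v_m^*$. The same holds along the paths by which a
central cocharacter of $L$ contracts $x_\pm$ to $y$. On the other hand, for
$x \in \mc O_{y'}$ the image of $x^2 E_{m+2}$ is an isotropic line in this plane, and it
depends continuously on $x$. For $x_\pm$ it is spanned by $u_m$. By the table
\begin{equation}\label{eq:lines}
x^2 E_{m+2} \text{ maps onto } \C v_m^* \text{ for } x = x_+ ,
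\text{ and onto } \C v_m \text{ for } x = x_- .
\end{equation}

\emph{Step 2: all values together.} The space $E$ is the orthogonal sum of $k$ spaces as in
Step 1. For $\epsilon \in \{\pm\}^k$, the direct sum $x_\epsilon$ of the elements
$x_{\epsilon_i}$ lies in $Y_\xi^- \cap \mc O_{y'}$. The $j$-th summand contributes $0$, $2$
or $4$ to the rank of $q_{m_i}$, according as $j < i$, $j = i$ or $j > i$. This holds both
for $y$ and for $y'$.

Let $V_i \subset V$ be the locus where $q_{m_i}$ has rank $2 + 4(k-i)$. The two families of
maximal isotropic subspaces of $E_{m_i} / \ker q_{m_i}(x)$ form a $K$-equivariant double
cover of $V_i$. It is trivial over $\mc O_{y'}$, because $K_{y'}$ is connected. It is also
trivial over $Y_\xi^- \cap V_i$, because that set contracts to $y$. Comparing two
trivializations gives a continuous function
\[
o_i : Y_\xi^- \cap \mc O_{y'} \to \{\pm 1\} .
\]
A direct sum of maximal isotropic subspaces changes family when one of the summands does.
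Hence, up to a constant sign, $o_i (x_\epsilon)$ is the product of the analogous functions
on the summands with $j \geq i$. So it does not depend on $\epsilon_j$ for $j < i$. By
\eqref{eq:lines} it changes sign when $\epsilon_i$ does. It follows that
$\epsilon \mapsto (o_1 (x_\epsilon),\ldots,o_k (x_\epsilon))$ is bijective. The $2^k$ points
$x_\epsilon$ therefore lie in different connected components.
\end{proof}

For $k = 1$ this says that there are two linearly independent homomorphisms
\[
\delta [-3/2,5/2] \times |\cdot|^{1/2} \rtimes 1 \longrightarrow
\delta [1/2,5/2] \times \delta [-1/2,3/2] \rtimes 1
\]
of representations of $SO_{13}(F)$.

\end{document}
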